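\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\DeclareMathOperator{\Opt}{Opt}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Id}{Id}

\begin{document}

\title[Uniqueness for generalized incompressible flows]{Uniqueness in the least action problem for generalized incompressible flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Brenier's relaxed least action problem for the incompressible Euler equations has at most one solution when the joint law of the initial and final positions has finite entropy. This solution uses a single trajectory for almost every pair of endpoints. The result holds on closed manifolds and on convex domains of any dimension, with no assumption on the pressure. For arbitrary data, we show that every solution is the only minimizer on each proper subinterval of time. On the torus, we deduce that a Baire generic measure preserving map is joined to the identity by a unique optimal flow, along which no particle splits. The proof is a quantitative form of a linear convexity argument used by Kitagawa and Pass for partial barycenters. It also gives uniqueness and pure strategies for variational first order mean field games with local or hard congestion.
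\end{abstract}

\maketitle

\section{Introduction}

We first fix some conventions. The letter $M$ stands either for a compact connected smooth Riemannian manifold without boundary, or for a compact convex subset of $\R^d$ with nonempty interior. Its volume measure, normalized to have mass one, is $m$, and $P_\tau=e^{\tau\Delta}$ is its heat semigroup, with Neumann conditions if there is a boundary. All measures are finite, positive and Borel. We put
\[
H(\alpha\mid\beta):=\int\log\frac{d\alpha}{d\beta}\,d\alpha
\]
if $\alpha\ll\beta$, and $H(\alpha\mid\beta):=+\infty$ otherwise. Finally, $\Gamma:=C([0,1];M)$, $e_t(\omega):=\omega(t)$, and the \emph{action} of a measure $\eta$ on $\Gamma$ is
\[
\A(\eta):=\int_\Gamma\int_0^1|\dot\omega(t)|^2\,dt\,\eta(d\omega),
\]
where the inner integral is $+\infty$ unless $\omega$ is absolutely continuous.

In this language, optimal transport with quadratic cost between probability measures $\mu$ and $\nu$ on $M$ is the problem
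\begin{equation}\label{OT}\tag{OT}
\min\{\A(\eta)\mid (e_0)_\#\eta=\mu,\ (e_1)_\#\eta=\nu\}.
\end{equation}
It can have many solutions. By the theorems of Brenier and McCann \cite{Bre91,McC01}, however, it has only one if $\mu$ is absolutely continuous, and almost every starting point is then assigned a single path.

Our subject is a problem with a continuum of marginal constraints. Call a probability measure $\eta$ on $\Gamma$ \emph{incompressible} if $(e_t)_\#\eta=m$ for all $t$, and let $\Pi$ be the set of measures on $M\times M$ with both marginals equal to $m$. For $\gamma\in\Pi$, the \emph{least action problem} is
\begin{equation}\label{LA}\tag{LA}
\min\{\A(\eta)\mid \eta\text{ incompressible},\ (e_0,e_1)_\#\eta=\gamma\}.
\end{equation}
We write $\Opt(\gamma)$ for the set of minimizers of finite action. Brenier \cite{Bre89} proposed \eqref{LA} as a relaxation of Arnold's description \cite{Arn66} of ideal fluid motions as geodesics of volume preserving diffeomorphisms, for which shortest paths need not exist \cite{Shn87}. The set $\Opt(\gamma)$ is nonempty as soon as there is a competitor of finite action. On the torus and the cube this is so for every $\gamma$ \cite{Bre89}; see \cite{AF09} for other domains.

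Much less is known about uniqueness. The gradient of the pressure, which is the Lagrange multiplier for incompressibility, is unique \cite{Bre93,Bre99}. The flow itself is unique when the data come from a classical solution on a sufficiently short time interval \cite{Bre89}. Bernot, Figalli and Santambrogio \cite{BFS09} obtained uniqueness in dimension one under regularity assumptions on the pressure, and they constructed a large family of distinct minimizers for the half turn of the disk.

In these examples $\gamma$ is singular. At the opposite end is the class of data with \emph{finite entropy}, $H(\gamma\mid m\otimes m)<\infty$. This class contains every coupling with a density in some $L^p$, $p>1$, and it is the one on which the viscous version of \eqref{LA} is posed \cite{ACLZ20}. Under a finite entropy assumption in the multiphase formulation, Brenier's conjecture that the averaged entropy is convex in time was proved by Lavenant \cite{Lav17} for a selected minimizer, and by Baradat and Monsaingeon \cite{BM20} for all minimizers. These works do not decide whether there can be more than one. We know of no counterpart for \eqref{LA} of the Brenier--McCann theorem, that is, of no result deducing uniqueness from the diffuseness of the data alone. Theorem~\ref{thm: main} below provides one: finite entropy suffices.

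Our starting point is the way Kitagawa and Pass \cite{KP15} prove uniqueness in multi-marginal partial transport. They replace the multi-marginal problem by a sum of two marginal problems. They observe that each term is convex under \emph{linear} interpolation of measures, and that if convexity is not strict between two measures, then the two optimal maps agree where the measures overlap. We also decompose the problem into two marginal problems, and we compare two parts of a single optimal flow. These parts need not overlap at all. We therefore create an overlap with the heat semigroup, and use a quantitative version of the equality case.

The decomposition is the one behind Brenier's multiphase formulation \cite{Bre99}. Let $L$ be a compact metric space, whose points we call labels. A \emph{labelled flow} is a probability measure $\eta$ on $\Gamma\times L$ such that $\A(\eta)<\infty$ and $\eta(\{\omega(t)\in\partial M\})=0$ for a.e.\ $t$; here the action is that of the marginal on $\Gamma$. We denote by $\lambda$ the marginal of $\eta$ on $L$, and set
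\[
\pi_t:=(e_t\times\Id)_\#\eta .
\]
On measures on $M\times L$ we let $P_\tau$ act in the first variable. We say that $\eta$ is \emph{stable} if there is $\Lambda\ge0$ with the following property: whenever $\tau\in C([0,1];[0,1])$ vanishes at $0$ and $1$, and $\tilde\eta$ is a measure on $\Gamma\times L$,
\begin{equation}\label{S}\tag{S}
(e_t\times\Id)_\#\tilde\eta=P_{\tau(t)}\pi_t\ \text{ for all }t
\quad\Longrightarrow\quad
\A(\tilde\eta)\ge\A(\eta)-\Lambda\max\tau .
\end{equation}
This notion is tied to \eqref{LA} by a simple observation.

\begin{prop}[Solutions of \eqref{LA} are stable]\label{prop: stable}
Let $\gamma\in\Pi$ and $\eta\in\Opt(\gamma)$. Then $(\Id,e_1)_\#\eta$ is a stable labelled flow, with $L=M$ and $\Lambda=0$.
\end{prop}

Most of our work goes into the next theorem.

\begin{thm}[Stable flows are deterministic]\label{thm: deterministic}
Let $\eta$ be a stable labelled flow. Suppose either that $0<t<1$, or that $t=0$ and $H(\pi_0\mid m\otimes\lambda)<\infty$. Then there is a Borel map $X:M\times L\to\Gamma$ such that $\omega=X(\omega(t),a)$ for $\eta$-a.e.\ $(\omega,a)$.
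\end{thm}

Together, the two statements lead to our main result.

\begin{thm}[Uniqueness of least action flows]\label{thm: main}
Let $\gamma\in\Pi$ and $\eta\in\Opt(\gamma)$.
\begin{enumerate}
\item If $H(\gamma\mid m\otimes m)<\infty$, then $\eta$ is the only element of $\Opt(\gamma)$, and $\eta$-a.e.\ path $\omega$ is a Borel function of $(\omega(0),\omega(1))$.
\item With no assumption on $\gamma$, let $0\le s<t\le1$ and $(s,t)\ne(0,1)$. Then $\eta$-a.e.\ path $\omega$ is a Borel function of $(\omega(s),\omega(t))$. Moreover, the restriction of $\eta$ to $[s,t]$ is the only solution of the least action problem on $[s,t]$ with endpoint law $(e_s,e_t)_\#\eta$.
\end{enumerate}
\end{thm}

The data in Arnold's problem have the form $\gamma_h:=(\Id,h)_\#m$ for a measure preserving map $h$, so their entropy is infinite. Particles may then be forced to split \cite{Bre89}; see \cite{Fri} for the same phenomenon in discrete time. Nevertheless, part (1) has a consequence for such data. Let $\mathbb S$ be the complete metric space of measure preserving Borel maps of $\T^d=\R^d/\mathbb Z^d$, with the $L^2$ distance.

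\begin{cor}\label{cor: generic}
For all $h$ in a dense $G_\delta$ subset of $\mathbb S$, the set $\Opt(\gamma_h)$ has exactly one element. It is the law of $t\mapsto g_t(x)$, with $x$ distributed according to $m$, for a family of maps $g_t\in\mathbb S$ with $g_0=\Id$ and $g_1=h$.
\end{cor}

It is tempting to try to prove Theorem~\ref{thm: main} through the pressure $p$. The trajectories of a solution locally minimize $\int(\frac12|\dot\omega|^2-p(t,\omega))\,dt$ in a suitable sense \cite{AF09}, and for smooth $p$ one could argue as for \eqref{OT}. But the general estimate of \cite{AF08} gives only $p\in L^2_{\rm loc}((0,1);BV_{\rm loc})$. This is far too weak for uniqueness in the equation $\ddot\omega=-\nabla p$, and it gives no control at the endpoints. The pressure will not appear in our proof.

Several of our tools have a history. The device of running a gradient flow for a variable time along a curve appears in \cite{EMR15}. It was applied to generalized flows in \cite{BM20}, and developed in metric spaces in \cite{MTV23}. Inequality \eqref{eqn: entropy cost} below is the basic estimate of those papers, while \eqref{eqn: dimension cost} is an infinitesimal form of the space-time contraction of \cite{Kuw15,EKS15}. Our Claim 2 is a relative of Brenier's weighted estimates on the velocity gradient \cite{Bre99}, and it takes the place of the commutator lemma of DiPerna and Lions \cite{DL89} (see \cite{AT14} for a heat semigroup version).

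\subsection{Interpretation of the uniqueness theorem}
One can think of $M$ as a region filled to capacity by a crowd, and of $\gamma$ as a table recording how many people must travel from each origin to each destination. A planner chooses routes of least total kinetic energy, subject to the capacity never being exceeded. In principle the planner may have to spread people with the same origin and destination over several routes, and may have many equally good plans. Theorem~\ref{thm: main} says that neither happens if the mutual information between origin and destination is finite. For an arbitrary table, it says that a traveller's position at any one intermediate time, together with the destination, determines the whole route.

\subsection{Organization of the paper}
Section~\ref{sec: connection} proves Proposition~\ref{prop: stable} and expresses stability in terms of curves of densities. Theorems~\ref{thm: deterministic} and \ref{thm: main} are proved in Section~\ref{sec: uniqueness}. Section~\ref{sec: other} contains examples of nonuniqueness and the proof of Corollary~\ref{cor: generic}. Section~\ref{sec: extension} treats other congestion costs, including those of mean field games. The notation of the main proof is listed in Appendix~\ref{app: notation}, and three claims used in it are proved in Appendix~\ref{app: claims}.

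\section{Connection between least action and the smoothing of phases}\label{sec: connection}

\begin{proof}[Proof of Proposition~\ref{prop: stable}]
Since $m(\partial M)=0$, the measure $(\Id,e_1)_\#\eta$ is a labelled flow. For this flow, $\pi_0=\gamma$, the measure $\pi_1$ is concentrated on the diagonal, and every $\pi_t$ has first marginal $m$. Let $\tau$ and $\tilde\eta$ be as in \eqref{S}. As $\tau(0)=\tau(1)=0$, under $\tilde\eta$ we have $\omega(1)=a$ almost surely, and $(\omega(0),a)$ has law $\gamma$. The law of $\omega(t)$ is $P_{\tau(t)}m=m$. So the marginal of $\tilde\eta$ on $\Gamma$ is admissible in \eqref{LA}, and $\A(\tilde\eta)\ge\A(\eta)$.
\end{proof}

We use two known properties of the heat semigroup. They hold on every compact space satisfying the Riemannian curvature-dimension condition $\mathrm{RCD}^*(K,d)$, and in particular on $M$; the interior smoothness below is ordinary parabolic regularity. See \cite{JLZ16} for the kernel bounds and \cite{BL06,EKS15} for the gradient estimate.

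\begin{description}
\item[{[P1]}] $P_\tau$ is a strongly continuous Markov semigroup on $C(M)$. It has a symmetric, strictly positive kernel $p_\tau(x,y)$ with respect to $m$. For each $\delta>0$, both $p$ and $\partial_\tau p$ are Lipschitz on $[\delta,1]\times M\times M$. For $f\in L^2(m)$, the function $P_\tau f(x)$ is smooth for $\tau>0$ and $x\notin\partial M$.
\item[{[P2]}] There is a constant $C_0>0$ such that, for Lipschitz $f$ and $0<\tau\le1$,
\[
|\nabla P_\tau f|^2+\frac{\tau}{C_0}(\Delta P_\tau f)^2\le(1+C_0\tau)\,P_\tau(|\nabla f|^2)\qquad\text{on }M\setminus\partial M .
\]
\end{description}

For a positive Lipschitz function $\rho$ on $M$ and $\xi\in L^2(m)$, put $\Ent(\rho):=\int\rho\log\rho\,dm$ and
\[
\|\xi\|_\rho:=\sup\Big\{\int f\xi\,dm\ \Big|\ f\text{ Lipschitz},\ \int|\nabla f|^2\rho\,dm\le1\Big\}.
\]
We say that a vector field $v$ \emph{represents} $\xi$ with respect to $\rho$ if $\int f\xi\,dm=\int\langle\nabla f,v\rangle\rho\,dm$ for all Lipschitz $f$. By the Riesz theorem, if $\|\xi\|_\rho$ is finite then it is the minimum of $\|v\|_{L^2(\rho m)}$ over such fields. The norm can be computed from a countable family of test functions dense in $H^1(M)$, so it depends measurably on parameters.

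Let $\theta\neq0$ be a measure on $\Gamma$ of finite action, with $\theta(\{\omega(t)\in\partial M\})=0$ for a.e.\ $t$. Let $\tau:[0,1]\to(0,1]$ be Lipschitz. We define
\begin{equation}\label{eqn: smoothed}
\rho_t(y):=\int_\Gamma p_{\tau(t)}(\omega(t),y)\,\theta(d\omega),\qquad
\K_\tau(\theta):=\int_0^1\|\partial_t\rho_t\|_{\rho_t}^2\,dt ,
\end{equation}
and we set $\K_\tau(0):=0$. Note that $\rho_t$ depends linearly on $\theta$. The next lemma bounds the cost of smoothing in two ways.

\begin{lem}\label{lem: cost}
The curve $t\mapsto\rho_t$ is absolutely continuous in $L^2(m)$, and $t\mapsto\Ent(\rho_t)$ is absolutely continuous. With $k(t):=\int|\dot\omega(t)|^2\theta(d\omega)$, we have for a.e.\ $t$
\begin{align}
\|\partial_t\rho_t\|_{\rho_t}^2&\le(1+C_0\tau)\Big(k(t)+C_0\,\theta(\Gamma)\,\frac{\dot\tau^2}{\tau}\Big),\label{eqn: dimension cost}\\
\|\partial_t\rho_t\|_{\rho_t}^2&\le(1+C_0\tau)\,k(t)-2\dot\tau\,\frac{d}{dt}\Ent(\rho_t).\label{eqn: entropy cost}
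\end{align}
\end{lem}

\begin{proof}
By [P1], the functions $\rho_t$ are uniformly Lipschitz and lie between two positive constants. Also
\[
\|\rho_t-\rho_s\|_\infty\le C\int_s^t\int_\Gamma(1+|\dot\omega(r)|)\,\theta(d\omega)\,dr .
\]
This gives both absolute continuity statements. As the mass of $\rho_t$ is constant, $\frac d{dt}\Ent(\rho_t)=\int\log\rho_t\,\partial_t\rho_t\,dm$ for a.e.\ $t$.

For $f\in L^2(m)$ we have $\int f\rho_t\,dm=\int P_{\tau(t)}f(\omega(t))\,\theta(d\omega)$, and $(t,x)\mapsto P_{\tau(t)}f(x)$ is Lipschitz. Almost every path lies off $\partial M$ at almost every time. So the chain rule and Fubini's theorem give, for a.e.\ $t$,
\begin{equation}\label{eqn: derivative}
\int f\,\partial_t\rho_t\,dm=\int_\Gamma\Big(\big\langle\nabla P_\tau f(\omega(t)),\dot\omega(t)\big\rangle+\dot\tau\,\Delta P_\tau f(\omega(t))\Big)\theta(d\omega).
\end{equation}
Both sides are continuous in $f\in L^2(m)$, so by separability the exceptional set of times can be chosen independent of $f$.

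Let $f$ be Lipschitz, and note that $\int P_\tau(|\nabla f|^2)(\omega(t))\,\theta(d\omega)=\int|\nabla f|^2\rho_t\,dm$. By the Cauchy--Schwarz inequality and [P2], the square of the right side of \eqref{eqn: derivative} is at most
\[
(1+C_0\tau)\Big(\int|\nabla f|^2\rho_t\,dm\Big)\Big(k(t)+C_0\,\theta(\Gamma)\frac{\dot\tau^2}{\tau}\Big).
\]
This proves \eqref{eqn: dimension cost}.

The second term in \eqref{eqn: derivative} integrates to $\dot\tau\int f\Delta\rho_t\,dm$. Estimating the first term alone, we find that $\partial_t\rho_t-\dot\tau\Delta\rho_t$ is represented by a field $w$ with $\int|w|^2\rho_t\,dm\le(1+C_0\tau)k(t)$. Since $\int f\Delta\rho_t\,dm=-\int\langle\nabla f,\nabla\rho_t\rangle\,dm$, the field $v:=w-\dot\tau\nabla\log\rho_t$ represents $\partial_t\rho_t$. Hence
\begin{align*}
\int|w|^2\rho_t\,dm&\ge\int|v|^2\rho_t\,dm+2\dot\tau\int\langle\nabla\log\rho_t,v\rangle\rho_t\,dm\\
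&\ge\|\partial_t\rho_t\|^2_{\rho_t}+2\dot\tau\int\log\rho_t\,\partial_t\rho_t\,dm,
\end{align*}
which gives \eqref{eqn: entropy cost}.
\end{proof}

We disintegrate a labelled flow as $\eta(d\omega,da)=\eta^a(d\omega)\lambda(da)$, and call the probability measures $\eta^a$ its \emph{phases}. By Fubini's theorem, for $\lambda$-a.e.\ $a$, Lemma~\ref{lem: cost} applies to $\eta^a$ and to all its nonzero submeasures. Stability provides a lower bound to set against those upper bounds.

\begin{lem}\label{lem: lower}
Let $\eta$ be a stable labelled flow. Let $\tau_n:[0,1]\to(0,1]$ be Lipschitz functions converging uniformly to a function $\tau$ with $\tau(0)=\tau(1)=0$. Then
\[
\liminf_{n\to\infty}\int_L\K_{\tau_n}(\eta^a)\,\lambda(da)\ge\A(\eta)-\Lambda\max\tau .
\]
\end{lem}

\begin{proof}
Call the integral on the left $K_n$. Passing to a subsequence, we may assume that $K_n$ converges to the lower limit and that this is finite. Let $\rho^a_t$ be given by \eqref{eqn: smoothed} for $\eta^a$ and $\tau_n$. Then $\pi^n_t:=P_{\tau_n(t)}\pi_t$ has density $\rho^a_t(y)$ with respect to $m\otimes\lambda$. Give $M\times L$ the metric $d_n:=(d_M^2+n\,d_L^2)^{1/2}$, and let $W_n$ be the associated quadratic Wasserstein distance. We first show that, for $s<t$,
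\begin{equation}\label{eqn: speed}
\frac{W_n^2(\pi^n_s,\pi^n_t)}{2(t-s)}\le\frac12\int_s^t\int_L\|\partial_r\rho^a_r\|_{\rho^a_r}^2\,\lambda(da)\,dr .
\end{equation}

Take Lipschitz functions $\varphi,\psi$ on $M\times L$ with $\psi(z')-\varphi(z)\le d_n^2(z,z')/(2(t-s))$. Fix $a$. Put $f_s:=\varphi(\cdot,a)$ and, for $r>s$,
\[
f_r(y):=\min_{x\in M}\Big\{\varphi(x,a)+\frac{d_M^2(x,y)}{2(r-s)}\Big\}.
\]
This Hopf--Lax evolution is Lipschitz on $[s,t]\times M$ and satisfies $\partial_rf+\frac12|\nabla f|^2\le0$ a.e. Moreover $f_t\ge\psi(\cdot,a)$. Therefore
\begin{align*}
\int\psi(\cdot,a)\rho^a_t\,dm-\int\varphi(\cdot,a)\rho^a_s\,dm
&\le\int_s^t\int\Big(f_r\,\partial_r\rho^a_r-\frac12|\nabla f_r|^2\rho^a_r\Big)dm\,dr\\
&\le\frac12\int_s^t\|\partial_r\rho_r^a\|^2_{\rho^a_r}\,dr .
\end{align*}
Integration in $a$ and Kantorovich duality yield \eqref{eqn: speed}.

We now use Lisini's superposition theorem \cite{Lis07}. It states that an absolutely continuous curve with square integrable speed in the quadratic Wasserstein space over a complete separable metric space is the family of time marginals of a measure on paths, whose action equals the integral of the squared speed. By \eqref{eqn: speed}, we obtain probability measures $\Theta_n$ on paths $(\omega(\cdot),a(\cdot))$ in $M\times L$, with marginals $\pi^n_t$, such that
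\[
\int\!\!\int_0^1\big(|\dot\omega|^2+n|\dot a|^2\big)\,dt\,d\Theta_n\le K_n ,
\]
where $|\dot a|$ is the metric speed. As $M\times L$ is compact, the $\Theta_n$ are tight by the Arzel\`a--Ascoli theorem. Let $\Theta$ be a weak limit point. By lower semicontinuity of the action, $a(\cdot)$ is constant $\Theta$-a.s. Thus $\Theta$ is a measure $\tilde\eta$ on $\Gamma\times L$, and $\A(\tilde\eta)\le\lim K_n$. By [P1] its time marginals are $P_{\tau(t)}\pi_t$, so \eqref{S} finishes the proof.
\end{proof}

\section{Uniqueness of the optimal flow}\label{sec: uniqueness}

\subsection{Outline of the proof}
Before giving the details, we describe the steps informally.
\begin{enumerate}[(I)]
\item We colour the trajectories of a stable flow with two colours. Let $U(t,0)$ be the conditional entropy of the colour, given the label and the position at time $t$. We want to show that it vanishes. If the colour is read off from the position at some time $t_*\in(0,1)$, it vanishes at $t=t_*$.
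\item We apply $P_\kappa$ to both colours, and call the resulting conditional entropy $U(t,\kappa)$. Kinetic energy is convex under linear interpolation, so merging the two colours within each phase saves an amount $D\ge0$. This saving controls the difference between their velocities. As a result $|\partial_tU|^2\le D\,\partial_\kappa U$ (Lemma~\ref{lem: convexity}).
\item Smoothing on an interior time interval costs $O(\kappa)$. By stability, the saving from merging is also $O(\kappa)$ (Claim 2).
\item Since $0\le U\le\log2$, the quantity $\kappa\,\partial_\kappa U$ tends to zero along a sequence (Claim 1). With (II) and (III), this forces $U(\cdot,0)$ to be constant on $(0,1)$.
\item A jump of $U(\cdot,0)$ at $t=0$ is the only remaining way for a particle to split. If the initial entropy is finite, such a jump makes the entropy of the coloured phases increase instantly. Then \eqref{eqn: entropy cost} produces a smoothing that violates stability (Claim 3).
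\end{enumerate}

\subsection{A quantitative lemma on convexity}
When $D=0$, the first inequality below says that two velocity fields agree where their densities overlap. It is the Eulerian counterpart of the first rigidity statement in \cite[Lemma 3.1]{KP15}.

\begin{lem}\label{lem: convexity}
For $i=0,1$, let $\rho^i$ be a positive Lipschitz function, let $\|\xi^i\|_{\rho^i}<\infty$, and let $v^i$ be the field of least norm representing $\xi^i$ with respect to $\rho^i$. Put $\rho:=\rho^0+\rho^1$ and
\begin{equation}\label{eqn: DJ}
\begin{aligned}
D&:=\|\xi^0\|_{\rho^0}^2+\|\xi^1\|_{\rho^1}^2-\|\xi^0+\xi^1\|_\rho^2,\\
J&:=\sum_{i=0}^1\int\Big|\nabla\log\frac{\rho^i}{\rho}\Big|^2\rho^i\,dm .
\end{aligned}
\end{equation}
Then
\[
D\ge\int\frac{\rho^0\rho^1}{\rho}|v^0-v^1|^2\,dm\ge0
\qquad\text{and}\qquad
\Big|\sum_{i=0}^1\int\xi^i\log\frac{\rho^i}{\rho}\,dm\Big|\le\sqrt{JD}.
\]
\end{lem}

\begin{proof}
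The field $v:=(\rho^0v^0+\rho^1v^1)/\rho$ represents $\xi^0+\xi^1$ with respect to $\rho$. Hence
\begin{align*}
D&\ge\int\Big(\sum_i|v^i|^2\rho^i-|v|^2\rho\Big)dm\\
&=\sum_i\int|v^i-v|^2\rho^i\,dm=\int\frac{\rho^0\rho^1}{\rho}|v^0-v^1|^2\,dm .
\end{align*}
Next, we have
\begin{equation}\label{eqn: cancellation}
\sum_i\rho^i\,\nabla\log\frac{\rho^i}{\rho}=\rho\,\nabla\frac{\rho^0+\rho^1}{\rho}=0 .
\end{equation}
Using the Lipschitz functions $\log(\rho^i/\rho)$ as test functions, and then \eqref{eqn: cancellation}, we get
\[
\sum_i\int\xi^i\log\frac{\rho^i}\rho\,dm=\sum_i\int\Big\langle\nabla\log\frac{\rho^i}{\rho},\,v^i-v\Big\rangle\rho^i\,dm .
\]
The second inequality follows from the Cauchy--Schwarz inequality and the first display.
\end{proof}

\subsection{Proof of uniqueness}
We will use two standard facts about measures of fixed masses on a compact metric space (see \cite[Section 9.4]{AGS08}). The relative entropy is jointly lower semicontinuous under weak convergence. It does not increase when the same Markov kernel is applied to both of its arguments.

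\begin{proof}[Proof of Theorem~\ref{thm: deterministic}]
Fix a Borel set $B\subset\Gamma$. Let $\eta^{a,1}$ and $\eta^{a,0}$ be the restrictions of $\eta^a$ to $B$ and to $\Gamma\setminus B$. Put
\[
\pi^i_t(dx,da):=(e_t)_\#\eta^{a,i}(dx)\,\lambda(da),
\]
so that $\pi_t=\pi^0_t+\pi^1_t$. For $t,\kappa\in[0,1]$ define
\[
U(t,\kappa):=-\sum_{i}H(P_\kappa\pi^i_t\mid P_\kappa\pi_t),\qquad
E(t,\kappa):=\sum_iH(P_\kappa\pi^i_t\mid m\otimes\lambda).
\]
If $q$ is the density of $P_\kappa\pi^1_t$ with respect to $P_\kappa\pi_t$, then $U(t,\kappa)$ is the integral of $-q\log q-(1-q)\log(1-q)$ against $P_\kappa\pi_t$. Thus $0\le U\le\log2$, and
\begin{equation}\label{eqn: singular}
U(t,0)=0\iff\pi^0_t\perp\pi^1_t .
\end{equation}
The chain rule for densities gives the following identity in $(-\infty,+\infty]$:
\begin{equation}\label{eqn: chain}
E(t,0)=H(\pi_t\mid m\otimes\lambda)-U(t,0).
\end{equation}

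For $\kappa>0$, let $\rho^{a,i}_{t,\kappa}$ be the density of $P_\kappa(e_t)_\#\eta^{a,i}$, and let $\rho^a_{t,\kappa}$ be the sum over $i$. Then $U(t,\kappa)=\int u^a(t,\kappa)\,\lambda(da)$, where
\[
u^a(t,\kappa):=\Ent(\rho^a_{t,\kappa})-\Ent(\rho^{a,0}_{t,\kappa})-\Ent(\rho^{a,1}_{t,\kappa})
\]
and $\Ent(0):=0$. Let $D^a(t,\kappa)$ and $J^a(t,\kappa)$ be the quantities \eqref{eqn: DJ} for $\rho^i=\rho^{a,i}_{t,\kappa}$ and $\xi^i=\partial_t\rho^{a,i}_{t,\kappa}$. If one of the measures $\eta^{a,i}$ is zero, then $u^a\equiv0$, and we set $D^a=J^a=0$.

We need the following two claims, whose proofs are given in Appendix~\ref{app: claims}.

\smallskip
\textbf{Claim 1:} \textit{For every $t\in[0,1]$, we have $U(t,\kappa)\to U(t,0)$ as $\kappa\to0$, and}
\[
\int_0^1\int_LJ^a(t,\kappa)\,\lambda(da)\,d\kappa\le\log2 .
\]

\textbf{Claim 2:} \textit{For $0<t_1<t_2<1$ there is a constant $C_1$ such that, for all $\kappa\in(0,1]$,}
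\[
\int_{t_1}^{t_2}\int_LD^a(t,\kappa)\,\lambda(da)\,dt\le C_1\kappa .
\]

Fix $\kappa>0$. By Lemma~\ref{lem: cost} with $\tau\equiv\kappa$, the function $u^a(\cdot,\kappa)$ is absolutely continuous. When both colours are present in the phase $a$,
\[
\partial_tu^a=-\sum_i\int\partial_t\rho^{a,i}_{t,\kappa}\,\log\frac{\rho^{a,i}_{t,\kappa}}{\rho^a_{t,\kappa}}\,dm .
\]
Lemma~\ref{lem: convexity} therefore gives $|\partial_tu^a|\le\sqrt{J^aD^a}$. Let $j(\kappa):=\int_0^1\int_LJ^a(t,\kappa)\,\lambda(da)\,dt$. Integrating in $t$ and $a$, and using the Cauchy--Schwarz inequality and Claim 2, we find
\[
|U(t_2,\kappa)-U(t_1,\kappa)|^2\le C_1\,\kappa\,j(\kappa).
\]
By Claim 1, $j$ is integrable on $(0,1)$. Since $1/\kappa$ is not, there is a sequence $\kappa_n\to0$ with $\kappa_nj(\kappa_n)\to0$. Passing to the limit along it, again by Claim 1, we conclude that
\begin{equation}\label{eqn: constant}
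U(\cdot,0)\text{ is equal to a constant }U_*\text{ on }(0,1).
\end{equation}

To reach the initial time we use one more claim, also proved in Appendix~\ref{app: claims}.

\smallskip
\textbf{Claim 3:} \textit{If $H(\pi_0\mid m\otimes\lambda)<\infty$, there is a constant $C_2$ such that $E(s,0)\le E(0,0)+C_2s$ for all $s\in(0,\frac12]$.}
\smallskip

Under this hypothesis, \eqref{eqn: chain}, \eqref{eqn: constant} and Claim 3 give
\[
H(\pi_s\mid m\otimes\lambda)-U_*\le H(\pi_0\mid m\otimes\lambda)-U(0,0)+C_2s .
\]
Paths are continuous, so $\pi_s\to\pi_0$ weakly as $s\to0$. By lower semicontinuity, and because $H(\pi_0\mid m\otimes\lambda)$ is finite, we obtain
\begin{equation}\label{eqn: initial}
U(0,0)\le U_* .
\end{equation}

Now take $B=\{\omega\mid\omega(t_*)\in O\}$, where $t_*\in(0,1)$ is rational and $O$ belongs to a countable base of open sets of $M$. Then $\pi^0_{t_*}\perp\pi^1_{t_*}$, so $U_*=0$. Let $t$ be as in the statement of the theorem. By \eqref{eqn: constant} or \eqref{eqn: initial} we have $U(t,0)=0$. By \eqref{eqn: singular}, the conditional probability of $B$ given $(\omega(t),a)$ is then almost surely $0$ or $1$. The sets $B$ of this form are countable in number and separate the points of $\Gamma$. Hence the conditional law of $\omega$ given $(\omega(t),a)$ is almost surely a Dirac mass, and its location defines the Borel map $X$.
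\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
(1) For the labelled flow in Proposition~\ref{prop: stable} we have $\lambda=m$ and $\pi_0=\gamma$. So by Theorem~\ref{thm: deterministic} with $t=0$, under every element of $\Opt(\gamma)$ the path is a Borel function of its endpoints. If $\eta,\eta'\in\Opt(\gamma)$, then $\frac12(\eta+\eta')\in\Opt(\gamma)$. The map $X$ attached to this average satisfies $\omega=X(\omega(0),\omega(1))$ almost everywhere for both $\eta$ and $\eta'$. Hence $\eta=X_\#\gamma=\eta'$.

(2) We begin with a gluing construction. Let $\sigma$ be an incompressible measure on paths defined on $[s,t]$, with endpoint law $(e_s,e_t)_\#\eta$. Draw $\omega$ according to $\eta$, and replace its piece over $[s,t]$ by a path drawn from $\sigma$ conditioned on the endpoints $(\omega(s),\omega(t))$. The law $\eta_\sigma$ of the new path is admissible in \eqref{LA}. Its action differs from that of $\eta$ only in the contribution of $[s,t]$. It follows that the restriction of $\eta$ to any subinterval is optimal, and that $\eta_\sigma\in\Opt(\gamma)$ whenever $\sigma$ is optimal.

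If $0<s<t=1$, the first assertion follows from Proposition~\ref{prop: stable} and Theorem~\ref{thm: deterministic}. If $0=s<t<1$, it follows by reversing time. If $0<s<t<1$, we apply the second case to the restriction of $\eta$ to $[s,1]$, after rescaling time. This shows that $\omega(1)$ is a function of $(\omega(s),\omega(t))$, and then so is $\omega$, by the first case.

Finally, let $\sigma$ be optimal on $[s,t]$. The flows $\eta$ and $\eta_\sigma$ have the same joint law at the times $s$ and $t$. Applying the first assertion to their average, as in (1), we get $\eta=\eta_\sigma$. Thus $\sigma$ is the restriction of $\eta$.
\end{proof}

\section{Other properties of the least action problem}\label{sec: other}

We first show that some diffuseness of $\gamma$ is needed in Theorem~\ref{thm: main}(1), even though $\gamma$ may be spread over a set of codimension only one. The same examples show that the pair $(s,t)=(0,1)$ must be excluded in part (2).

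\begin{ex}\label{ex: torus}
Let $M=\T^d$, and let $\gamma$ be the uniform probability measure on the hypersurface $\{(x,y)\mid y_1-x_1=\frac12\}$. Let $x$ and $z$ be independent and uniform on $\T^d$ and $[-\frac12,\frac12]^{d-1}$. Let $\eta^\pm$ be the law of the path $t\mapsto x+t(\pm\frac12,z)$. Both measures are incompressible and have endpoint law $\gamma$. Both are concentrated on minimizing geodesics of constant speed. They are therefore distinct elements of $\Opt(\gamma)$.
\end{ex}

\begin{ex}
Nonuniqueness is not only a matter of topology, as an example from \cite{Bre89} shows. Let $M$ be the unit disk and $h(x)=-x$. Wirtinger's inequality gives $\int_0^1|\dot\omega|^2dt\ge\pi^2\int_0^1|\omega|^2dt$ when $\omega(1)=-\omega(0)$. So every competitor for $\gamma_h$ has action at least $\pi^2\int|x|^2dm$. The clockwise and counterclockwise rigid rotations both attain this value.
\end{ex}

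\begin{rmk}
We do not know whether finite entropy can be weakened to $\gamma\ll m\otimes m$. The hypothesis is used only in the passage from \eqref{eqn: constant} to \eqref{eqn: initial}.
\end{rmk}

We now show that the behavior in these examples is exceptional. We rely on two known results for $M=\T^d$. First, the minimal value in \eqref{LA} is finite and is a continuous function of $\gamma\in\Pi$ for the weak topology \cite{Bre89,Bar19}. Second, $h\mapsto\gamma_h$ is a homeomorphism of $\mathbb S$ onto a dense subset of $\Pi$ \cite{Bro66}.

\begin{proof}[Proof of Corollary~\ref{cor: generic}]
Choose continuous functions $\phi_k:\Gamma\to[0,1]$, $k\ge1$, that separate points. For a probability measure $\eta$ on $\Gamma$, put
\[
R(\eta):=\sum_{k\ge1}2^{-k}\inf_{f\in C(M\times M)}\int\big|\phi_k(\omega)-f(\omega(0),\omega(1))\big|^2\,\eta(d\omega).
\]
Each infimum is weakly upper semicontinuous in $\eta$ and at most one, so $R$ is upper semicontinuous. Continuous functions are dense in $L^2$ of the endpoint law. Hence $R(\eta)=0$ exactly when $\eta$-a.e.\ path is a Borel function of its endpoints. Let
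\[
G_n:=\{\gamma\in\Pi\mid R(\eta)<1/n\text{ for all }\eta\in\Opt(\gamma)\}.
\]

The set $G_n$ is open. Indeed, suppose that $\gamma_l\to\gamma$, that $\eta_l\in\Opt(\gamma_l)$, and that $R(\eta_l)\ge1/n$. The actions $\A(\eta_l)$ converge to the minimal value for $\gamma$. So a subsequence of $(\eta_l)$ converges weakly, and by lower semicontinuity of $\A$ its limit $\eta$ lies in $\Opt(\gamma)$. As $R(\eta)\ge1/n$, we have $\gamma\notin G_n$.

The set $G_n$ is also dense. For $\gamma\in\Pi$ and $\kappa>0$, the coupling $P_\kappa\gamma\in\Pi$ has a bounded density, so it lies in $G_n$ by Theorem~\ref{thm: main}(1). It converges to $\gamma$ as $\kappa\to0$.

Consequently each set $\{h\in\mathbb S\mid\gamma_h\in G_n\}$ is open and dense in $\mathbb S$. By Baire's theorem, their intersection is a dense $G_\delta$. For $h$ in this intersection, $R$ vanishes on $\Opt(\gamma_h)$. Averaging, as in the proof of Theorem~\ref{thm: main}(1), shows that $\Opt(\gamma_h)$ has a single element $X_\#\gamma_h$. It remains to put $g_t(x):=X(x,h(x))(t)$.
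\end{proof}

The maps $g_t$ are not asserted to be invertible. Trajectories issuing from different points may still cross.

\section{Extension to more general congestion costs}\label{sec: extension}

Theorem~\ref{thm: deterministic} applies well beyond the incompressible case. Consider data satisfying the following conditions.

\begin{description}
\item[{[H1]}] $F:[0,\infty)\to(-\infty,+\infty]$ is convex and lower semicontinuous. We put $\mathcal F(\mu):=\int F(\rho)\,dm$ if $\mu=\rho m$, and $\mathcal F(\mu):=+\infty$ if $\mu$ is not absolutely continuous.
\item[{[H2]}] $V:[0,1]\times M\to\R$ is bounded and Borel, and there is $\Lambda\geq 0$ such that $P_\tau V(t,\cdot)\le V(t,\cdot)+\Lambda\tau$ for all $t,\tau\in[0,1]$.
\item[{[H3]}] $L$ is a compact metric space, and $\Psi$ is a function from the probability measures on $M\times L$ to $(-\infty,+\infty]$ which is convex under linear interpolation.
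\item[{[H4]}] $\bar\pi$ is a probability measure on $M\times L$, with second marginal $\lambda$, such that $H(\bar\pi\mid m\otimes\lambda)<\infty$.
\end{description}

On a closed manifold, [H2] holds if the functions $V(t,\cdot)$ are bounded in $C^2$. Condition [H3] allows us to prescribe the final distribution, by taking $\Psi$ to vanish at one measure and to be infinite elsewhere. For a probability measure $\eta$ on $\Gamma\times L$, let $\pi_t$ be as before and let $\mu_t$ be its marginal on $M$. We consider
\begin{equation}\label{GC}\tag{GC}
\min\Big\{\A(\eta)+\int_0^1\Big(\mathcal F(\mu_t)+\int V(t,\cdot)\,d\mu_t\Big)dt+\Psi(\pi_1)\ \Big|\ \pi_0=\bar\pi\Big\}.
\end{equation}

\begin{thm}\label{thm: general}
Under {\rm[H1]--[H4]}, problem \eqref{GC} has at most one minimizer of finite cost. Under this minimizer, $\omega$ is almost surely a Borel function of $(\omega(0),a)$. For each $t\in(0,1)$ it is also almost surely a Borel function of $(\omega(t),a)$.
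\end{thm}

\begin{proof}
Let $\eta$ be a minimizer of finite cost. As $F$ is bounded below by an affine function, each term of the cost is finite. In particular $\mu_t\ll m$ for a.e.\ $t$, so $\eta$ is a labelled flow.

Let $\tau$ and $\tilde\eta$ be as in \eqref{S}. Then $\tilde\eta$ has the same $\pi_0$ and $\pi_1$ as $\eta$, and its marginal on $M$ at time $t$ is $P_{\tau(t)}\mu_t$. Jensen's inequality and [H2] give
\[
\mathcal F(P_{\tau}\mu_t)\le\mathcal F(\mu_t),\qquad
\int V(t,\cdot)\,dP_{\tau}\mu_t\le\int V(t,\cdot)\,d\mu_t+\Lambda\tau .
\]
Minimality of $\eta$ therefore implies $\A(\tilde\eta)\ge\A(\eta)-\Lambda\max\tau$. So $\eta$ is stable, and Theorem~\ref{thm: deterministic} gives the last two assertions.

The cost is convex in $\eta$, so the average of two minimizers is a minimizer. If $X$ is the map attached to this average at time $0$, then both minimizers are the image of $\bar\pi$ under $(x,a)\mapsto(X(x,a),a)$.
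\end{proof}

We point out two special cases. First, let $F$ vanish on $[0,1]$ and be infinite elsewhere, which forces $\mu_t=m$. Let $L$ be finite, and prescribe $\pi_1$. This is the Lagrangian form of Brenier's incompressible model with finitely many phases \cite{Bre97}. Here [H4] is automatic, since $\bar\pi$ has first marginal $m$ and hence a bounded density with respect to $m\otimes\lambda$. Uniqueness therefore holds in that model for all data.

Second, let $L$ be a single point. Then \eqref{GC} is the variational form of a first order mean field game, or of a planning problem, with quadratic Hamiltonian and local coupling \cite{Car15,OPS19}. A hard density constraint, as in \cite{CMS16}, corresponds to $F=+\infty$ above a threshold. In those works uniqueness of the density is obtained from strict convexity of $F$, and the players' strategies are described by a measure on paths obtained by superposition. Weighted Sobolev estimates for the velocity are proved in \cite{GM18}. When the initial density has finite entropy, Theorem~\ref{thm: general} shows that strict convexity is not needed, that the optimal measure on paths is itself unique, and that the strategies are pure.

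\appendix

\section{Summary of notation}\label{app: notation}

In the proof of Theorem~\ref{thm: deterministic}, the superscript $a\in L$ is a label and $i\in\{0,1\}$ is a colour. The letters $s,t$ denote physical times, while $\kappa,\tau,\delta$ denote times for the heat semigroup.
\begin{itemize}
\item $\eta^a$ is a phase, and $\eta^{a,i}$ is its part of colour $i$.
\item $\pi_t$ is the joint law of the position at time $t$ and the label, and $\pi^i_t$ is its part of colour $i$.
\item $\rho^{a,i}_{t,\kappa}$ is the density of $P_\kappa(e_t)_\#\eta^{a,i}$.
\item $\K_\tau(\theta)$ is the kinetic energy \eqref{eqn: smoothed} of the smoothed marginals of $\theta$.
\item $U(t,\kappa)=\int u^a(t,\kappa)\,\lambda(da)$ is the conditional entropy of the colour.
\item $E(t,\kappa)$ is the total entropy of the coloured phases.
\item $D^a$ and $J^a$ are the convexity defect and the relative Fisher information defined in \eqref{eqn: DJ}.
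\end{itemize}

\section{Proofs of the claims}\label{app: claims}

\begin{proof}[Proof of Claim 1]
Monotonicity of relative entropy under $P_\kappa$ gives $U(t,\kappa)\ge U(t,0)$. Lower semicontinuity and [P1] give $\limsup_{\kappa\to0}U(t,\kappa)\le U(t,0)$. This proves the convergence.

Fix a phase in which both colours are present, and drop the indices $a,t,\kappa$ from the densities. For $\kappa>0$ we have $\partial_\kappa\rho^i=\Delta\rho^i$. Integrating by parts and using \eqref{eqn: cancellation},
\begin{align*}
\partial_\kappa u^a&=-\sum_i\int\Delta\rho^i\,\log\frac{\rho^i}{\rho}\,dm\\
&=\sum_i\int\Big\langle\nabla\log\frac{\rho^i}\rho,\ \nabla\log\rho^i-\nabla\log\rho\Big\rangle\rho^i\,dm=J^a .
\end{align*}
Hence $\int_\delta^1\int_LJ^a\,d\lambda\,d\kappa=U(t,1)-U(t,\delta)\le\log2$ for every $\delta>0$, and we let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Claim 2]
Choose a Lipschitz function $\zeta:[0,1]\to[0,1]$ which vanishes at $0$ and $1$ and equals $1$ on $[t_1,t_2]$. For $0<\delta<\kappa$, put $\tau_\delta:=\delta+(\kappa-\delta)\zeta^2$. Then
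\[
0<\tau_\delta\le\kappa,\qquad\tau_\delta=\kappa\ \text{ on }[t_1,t_2],\qquad\dot\tau_\delta^2/\tau_\delta\le4\kappa\dot\zeta^2 .
\]
We apply \eqref{eqn: dimension cost} to each nonzero $\eta^{a,i}$, sum over $i$, and integrate in $t$ and $a$. This gives
\begin{align*}
\sum_i\int_L\K_{\tau_\delta}(\eta^{a,i})\,\lambda(da)
&\le(1+C_0\kappa)\Big(\A(\eta)+4C_0\kappa\int_0^1\dot\zeta^2dt\Big)\\
&\le\A(\eta)+C\kappa ,
\end{align*}
with $C$ independent of $\kappa$ and $\delta$.

On the other hand, the convexity defect between the two colours smoothed by $\tau_\delta$ is nonnegative at a.e.\ time, by Lemma~\ref{lem: convexity}. It equals $D^a(t,\kappa)$ for a.e.\ $t\in[t_1,t_2]$. Thus
\[
\sum_i\K_{\tau_\delta}(\eta^{a,i})\ge\K_{\tau_\delta}(\eta^a)+\int_{t_1}^{t_2}D^a(t,\kappa)\,dt .
\]
We integrate in $a$ and let $\delta\to0$. Since $\tau_\delta\to\kappa\zeta^2$ uniformly, Lemma~\ref{lem: lower} yields
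\[
\A(\eta)-\Lambda\kappa+\int_L\int_{t_1}^{t_2}D^a(t,\kappa)\,dt\,\lambda(da)\le\A(\eta)+C\kappa .
\]
The claim follows with $C_1=C+\Lambda$.
\end{proof}

\begin{proof}[Proof of Claim 3]
By \eqref{eqn: chain}, $E(0,0)$ is finite. Fix $s\in(0,\frac12]$ and $\kappa\in(0,1]$, and define
\[
\tau(t):=\begin{cases}\kappa t,&0\le t\le s,\\[4pt] \kappa s\Big(\dfrac{1-t}{1-s}\Big)^2,&s\le t\le1.\end{cases}
\]
For $0<\delta\le\kappa s$, put $\tau_\delta:=\tau+\delta$. Then
\[
\tau_\delta\le2\kappa s\le1,\qquad\int_s^1\frac{\dot\tau_\delta^2}{\tau_\delta}\,dt\le\frac{4\kappa s}{1-s}\le8\kappa s .
\]
By Lemma~\ref{lem: convexity}, $\K_{\tau_\delta}(\eta^a)\le\sum_i\K_{\tau_\delta}(\eta^{a,i})$. For each nonzero $\eta^{a,i}$ we use \eqref{eqn: entropy cost} on $[0,s]$, where $\dot\tau_\delta=\kappa$, and \eqref{eqn: dimension cost} on $[s,1]$. The entropies that appear are bounded uniformly in $a$, because $\tau_\delta\ge\delta$. Summing and integrating, we obtain
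\begin{align*}
\int_L\K_{\tau_\delta}(\eta^a)\,\lambda(da)&\le(1+2C_0\kappa s)\big(\A(\eta)+8C_0\kappa s\big)\\
&\qquad-2\kappa\big(E(s,\kappa s+\delta)-E(0,\delta)\big).
\end{align*}

The measure $m\otimes\lambda$ is invariant under the heat semigroup, so $E$ is nonincreasing in its second argument. In particular $E(0,\delta)\le E(0,0)$ and $E(s,\kappa s+\delta)\ge E(s,2\kappa s)$. We let $\delta\to0$ and apply Lemma~\ref{lem: lower}, with $\max\tau=\kappa s$, to get
\[
\A(\eta)-\Lambda\kappa s\le\A(\eta)+C\kappa s-2\kappa\big(E(s,2\kappa s)-E(0,0)\big),
\]
where $C$ depends only on $C_0$ and $\A(\eta)$. After division by $2\kappa$, this reads
\[
E(s,2\kappa s)\le E(0,0)+\tfrac12(C+\Lambda)s .
\]
Letting $\kappa\to0$ and using lower semicontinuity of the relative entropy proves the claim.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AF08} L. Ambrosio and A. Figalli, On the regularity of the pressure field of Brenier's weak solutions to incompressible Euler equations, \emph{Calc. Var. Partial Differential Equations} 31 (2008).

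\bibitem{AF09} L. Ambrosio and A. Figalli, Geodesics in the space of measure-preserving maps and plans, \emph{Arch. Ration. Mech. Anal.} 194 (2009).

\bibitem{AGS08} L. Ambrosio, N. Gigli and G. Savar\'e, \emph{Gradient flows in metric spaces and in the space of probability measures}, 2nd ed., Birkh\"auser, 2008.

\bibitem{AT14} L. Ambrosio and D. Trevisan, Well-posedness of Lagrangian flows and continuity equations in metric measure spaces, \emph{Anal. PDE} 7 (2014).

\bibitem{ACLZ20} M. Arnaudon, A. B. Cruzeiro, C. L\'eonard and J.-C. Zambrini, An entropic interpolation problem for incompressible viscous fluids, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 56 (2020).

\bibitem{Arn66} V. Arnold, Sur la g\'eom\'etrie diff\'erentielle des groupes de Lie de dimension infinie et ses applications \`a l'hydrodynamique des fluides parfaits, \emph{Ann. Inst. Fourier} 16 (1966).

\bibitem{BL06} D. Bakry and M. Ledoux, A logarithmic Sobolev form of the Li--Yau parabolic inequality, \emph{Rev. Mat. Iberoam.} 22 (2006).

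\bibitem{Bar19} A. Baradat, Continuous dependence of the pressure field with respect to endpoints for ideal incompressible fluids, \emph{Calc. Var. Partial Differential Equations} 58 (2019).

\bibitem{BM20} A. Baradat and L. Monsaingeon, Small noise limit and convexity for generalized incompressible flows, Schr\"odinger problems, and optimal transport, \emph{Arch. Ration. Mech. Anal.} 235 (2020).

\bibitem{BFS09} M. Bernot, A. Figalli and F. Santambrogio, Generalized solutions for the Euler equations in one and two dimensions, \emph{J. Math. Pures Appl.} 91 (2009).

\bibitem{Bre89} Y. Brenier, The least action principle and the related concept of generalized flows for incompressible perfect fluids, \emph{J. Amer. Math. Soc.} 2 (1989).

\bibitem{Bre91} Y. Brenier, Polar factorization and monotone rearrangement of vector-valued functions, \emph{Comm. Pure Appl. Math.} 44 (1991).

\bibitem{Bre93} Y. Brenier, The dual least action problem for an ideal, incompressible fluid, \emph{Arch. Ration. Mech. Anal.} 122 (1993).

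\bibitem{Bre97} Y. Brenier, A homogenized model for vortex sheets, \emph{Arch. Ration. Mech. Anal.} 138 (1997).

\bibitem{Bre99} Y. Brenier, Minimal geodesics on groups of volume-preserving maps and generalized solutions of the Euler equations, \emph{Comm. Pure Appl. Math.} 52 (1999).

\bibitem{Bro66} J. R. Brown, Approximation theorems for Markov operators, \emph{Pacific J. Math.} 16 (1966).

\bibitem{Car15} P. Cardaliaguet, Weak solutions for first order mean field games with local coupling, in \emph{Analysis and geometry in control theory and its applications}, Springer, 2015.

\bibitem{CMS16} P. Cardaliaguet, A. R. M\'esz\'aros and F. Santambrogio, First order mean field games with density constraints: pressure equals price, \emph{SIAM J. Control Optim.} 54 (2016).

\bibitem{DL89} R. J. DiPerna and P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, \emph{Invent. Math.} 98 (1989).

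\bibitem{EKS15} M. Erbar, K. Kuwada and K.-T. Sturm, On the equivalence of the entropic curvature-dimension condition and Bochner's inequality on metric measure spaces, \emph{Invent. Math.} 201 (2015).

\bibitem{EMR15} M. Erbar, J. Maas and D. R. M. Renger, From large deviations to Wasserstein gradient flows in multiple dimensions, \emph{Electron. Commun. Probab.} 20 (2015).

\bibitem{Fri} G. Friesecke, Mass splitting in the time-discrete generalized Euler equations and non-Monge solutions in multi-marginal optimal transport, preprint.

\bibitem{GM18} P. J. Graber and A. R. M\'esz\'aros, Sobolev regularity for first order mean field games, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 35 (2018).

\bibitem{JLZ16} R. Jiang, H. Li and H. Zhang, Heat kernel bounds on metric measure spaces and some applications, \emph{Potential Anal.} 44 (2016).

\bibitem{KP15} J. Kitagawa and B. Pass, The multi-marginal optimal partial transport problem, \emph{Forum Math. Sigma} 3 (2015); arXiv:1401.7255.

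\bibitem{Kuw15} K. Kuwada, Space-time Wasserstein controls and Bakry--Ledoux type gradient estimates, \emph{Calc. Var. Partial Differential Equations} 54 (2015).

\bibitem{Lav17} H. Lavenant, Time-convexity of the entropy in the multiphasic formulation of the incompressible Euler equation, \emph{Calc. Var. Partial Differential Equations} 56 (2017).

\bibitem{Lis07} S. Lisini, Characterization of absolutely continuous curves in Wasserstein spaces, \emph{Calc. Var. Partial Differential Equations} 28 (2007).

\bibitem{McC01} R. J. McCann, Polar factorization of maps on Riemannian manifolds, \emph{Geom. Funct. Anal.} 11 (2001).

\bibitem{MTV23} L. Monsaingeon, L. Tamanini and D. Vorotnikov, The dynamical Schr\"odinger problem in abstract metric spaces, \emph{Adv. Math.} 426 (2023); arXiv:2012.12005.

\bibitem{OPS19} C. Orrieri, A. Porretta and G. Savar\'e, A variational approach to the mean field planning problem, \emph{J. Funct. Anal.} 277 (2019).

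\bibitem{Shn87} A. I. Shnirelman, On the geometry of the group of diffeomorphisms and the dynamics of an ideal incompressible fluid, \emph{Math. USSR-Sb.} 56 (1987).

\end{thebibliography}

\end{document}
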